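# Subquadratic Quantum Query Algorithms for Diameter, Radius, and Directed Girth, and a Tight Bound for the Graph Median

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the exact diameter, radius, and median of a weighted $n$-vertex graph, and a minimum-weight cycle of a directed graph, can each be found with $\tilde O(n^{7/4})$ quantum queries to the adjacency matrix. To our knowledge, these are the first truly subquadratic bounds for these problems, and they refute a recent prediction that directed girth needs nearly $n^2$ queries. We also prove that finding a median requires $\tilde\Omega(n^{7/4})$ queries, even in unweighted undirected graphs, so $7/4$ is the exact exponent for that problem.

**Keywords:** quantum query complexity, diameter, radius, girth, graph median, shortest paths

## 1 Introduction

Several of the most basic parameters of a graph are computed by the same three-step routine:

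1. ***Search***: from each vertex, $s$, find the distances, $d(s,v)$, to all other vertices.
2. ***Score***: summarize the search from $s$ by one number.
3. ***Select***: report the vertex with the best score.

If the score is the eccentricity, $\max_v d(s,v)$, then the largest score is the ***diameter*** and the smallest is the ***radius***. If the score is $\sum_v d(s,v)$, then a vertex of smallest score is a ***median***. If the graph is directed and the score is the weight of a lightest cycle through $s$, then the routine finds a ***minimum-weight cycle***, whose weight in the unweighted case is the ***directed girth***. These problems are central to fine-grained complexity; see, e.g., Vassilevska Williams and Williams [24] and Abboud, Grandoni, and Vassilevska Williams [1].

Classically, one cannot avoid reading a constant fraction of the adjacency matrix. For example, deleting one edge from a complete graph changes its diameter, and adding one arc to a transitive tournament creates a cycle. A quantum computer can carry out a single search with $\tilde O(n^{3/2})$ queries, as shown by Dürr, Heiligman, Høyer, and Mhalla [10]. (Throughout, $\tilde O$ and $\tilde\Omega$ hide polylogarithmic factors.) It can also select the best of $n$ scores after $O(\sqrt n)$ evaluations [11]. But the product of these two bounds is no better than reading the whole input. In this paper, we ask whether a polynomial quantum saving is possible.

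**Additional Related Work.** Wesołowski and Bao [25] compute the diameter and radius of an $m$-edge graph in $\tilde O(n\sqrt m)$ time in the adjacency-list model, which is quadratic for dense graphs. Gilani, Le Gall, and Zhou [13] study the special case of deciding whether the diameter is at most two. Goyal [14] finds a minimum-weight cycle in an *undirected* graph with $\tilde O(n^{833/528})$ queries. His method relies on the Moore bound, which fails for directed graphs. For the directed problem he lists only the trivial $O(n^2)$ upper bound, and he states the belief that nearly $n^2$ queries are needed even to decide whether the directed girth is at most $\log n$.

The closest result to our general theorem is due to Bun, Kothari, and Thaler [5]. They evaluate a function, $f$, of AND gates on $N$ shared input bits with $\tilde O(\sqrt{Q(f)N})$ queries, where $Q(f)$ is the quantum query complexity of $f$. In their setting the bits read by each gate are known in advance, whereas the entries read by a shortest-path search depend on the graph.

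Magniez, Santha, and Szegedy [20] and Le Gall [17] use a random sample of vertices to discard candidate pairs in triangle finding. Goyal [15] extends this to weighted triangles by the same symmetry argument that we use in Lemma 3; see also Clarkson and Shor [7]. Computing global information first, and then treating the subproblems separately and without recursion, is the combine-and-conquer scheme of Fukuzawa, Goodrich, and Irani [12], whose names for the two steps we use.

**Our Results.** We show that $\tilde O(n^{7/4})$ quantum queries suffice for the diameter, radius, and median of a directed or undirected graph, and for a minimum-weight directed cycle. The weights may be arbitrary positive integers, and the bounds do not depend on their size. The same bound holds for the second shortest path and for the lightest cycle of any fixed length.

All of these follow from one general theorem. Suppose that $M$ adaptive classical procedures share an input with $N$ entries, which they access by comparing entries to thresholds. Suppose also that each procedure examines each entry at most $L$ times, and finds an entry below its threshold at most $G$ times in all. Then the best of the $M$ outputs can be found with
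$$\tilde O\big(M^{1/4}\sqrt{LNG}\big)$$
queries. Treating the procedures as black boxes gives $M^{1/2}$ in place of $M^{1/4}$.

We also prove that finding a median requires $\tilde\Omega(n^{7/4})$ queries, even in unweighted undirected graphs of diameter at most four. Thus, our median algorithm is optimal up to polylogarithmic factors, and the exponent $1/4$ in the general theorem cannot be lowered. For the other problems we do not prove a matching lower bound. All of our bounds count queries, and we make no claim of subquadratic running time. See Table 1.

| Problem | Previous upper bound | **This work** | Lower bound |
|---|---|---|---|
| Diameter, radius | $O(n^2)$ | $\tilde O(n^{7/4})$ | $\Omega(n^{3/2})$, from connectivity [10] |
| Minimum-weight directed cycle | $O(n^2)$ | $\tilde O(n^{7/4})$ | $\Omega(n^{3/2})$ [14] |
| Directed girth at most $\log n$ | $O\big(n^2\sqrt{\log\log n/\log n}\big)$ [14] | $\tilde O(n^{7/4})$ | $n^{13/12-o(1)}$ [8, 14] |
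| Median | $O(n^2)$ | $\tilde O(n^{7/4})$ | $\tilde\Omega(n^{7/4})$, **this work** |

**Table 1.** Quantum query bounds for $n$-vertex graphs in the adjacency-matrix model.

## 2 Preliminaries

An input is a string $x\in\Sigma^N$, where $\Sigma=\{1,\dots,W\}\cup\{\infty\}$. A query applies the unitary $|e\rangle|b\rangle\mapsto|e\rangle|b\oplus x_e\rangle$, with the elements of $\Sigma$ written in binary. All other operations are free. Unless we say otherwise, an algorithm must be correct with probability at least $2/3$. We write $H_j=\sum_{i\le j}1/i\le 1+\ln j$.

For a graph, the entries are the weights, $w(u,v)$, of the ordered pairs of distinct vertices, with $\infty$ marking a missing arc. An undirected graph is one with symmetric weights.

A **test** is a pair $(e,\theta)$, where $e$ is the index of an entry and $\theta\in\mathbb Z\cup\{\infty\}$. It is a **hit** if $x_e<\theta$, in which case it reveals $x_e$. Otherwise, it is a **miss** and reveals only that $x_e\ge\theta$.

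A **scan** is a deterministic procedure that accesses $x$ only through finitely many adaptively chosen tests and then returns an output. We may view it as a decision tree in which each internal node has one child for a miss and one child for each value that a hit could reveal.

For example, breadth-first search in an unweighted graph is a scan. When $u$ leaves the queue, we test the pair $(u,v)$ with threshold $\infty$ for each undiscovered vertex $v$. Each pair is tested at most once, and there are fewer than $n$ hits.

**Quantum Subroutines.** Our algorithms use two known results. In both, the hidden constant does not depend on $\Sigma$. The first is due to Lin and Lin [19] for Boolean inputs and to Beigi and Taghavi [4] for general alphabets. We state it for the strategy that always guesses "miss."

**Theorem 1** (Guessing decision trees [4, 19]). *Let $R,G\ge1$. If a scan makes at most $R$ tests and has at most $G$ hits on every input, then its output can be computed with $O(\sqrt{RG})$ quantum queries.*

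If such bounds hold only on the inputs of interest, we apply Theorem 1 to the scan that aborts as soon as it exceeds one of them.

**Theorem 2** (Dual adversary bound [18]). *Let $F:D\to\{0,1\}$, where $D\subseteq\Sigma^N$. Suppose there are vectors $u_{x,e}$ and $v_{y,e}$ such that*
$$\sum_{e:\,x_e\ne y_e}\langle u_{x,e},v_{y,e}\rangle=1\qquad\text{whenever }F(x)=1\text{ and }F(y)=0.$$
*If $\sum_e\|u_{x,e}\|^2\le C_1$ and $\sum_e\|v_{y,e}\|^2\le C_0$ for all such $x$ and $y$, then $F$ can be computed with $O(\sqrt{C_0C_1})$ quantum queries.*

## 3 Quantum Minimization over Scans

In this section, we are given scans $A_1,\dots,A_M$ on a common input $x\in\Sigma^N$, with outputs in a totally ordered set, and we want the smallest output. Each scan tests each entry at most $L$ times, and we are promised that each has at most $G$ hits on $x$, where $L,G\ge 1$ are known.

Let us first describe the idea for breadth-first search. One search costs $O(n^{3/2})$ queries and finds fewer than $n$ edges, but its misses may certify nearly $n^2$ non-edges. After we run $t$ searches from random sources, a typical further search tests only about $n^2/t$ pairs that none of them tested, so its cost drops to about $n^{3/2}/\sqrt t$. The sampled searches benefit from one another in the same way, and together they cost about $n^{3/2}\sqrt t$. Selecting the best of all $n$ sources then costs about $n^2/\sqrt t$, and the two terms balance at $t=\sqrt n$.

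In general, we keep the shared information in a **table**. For each entry $e$, it stores a lower bound $\lambda(e)\le x_e$, initially $1$, and possibly the value $x_e$ itself. A test $(e,\theta)$ is **settled** if $x_e$ is stored or $\theta\le\lambda(e)$. In either case, the table determines the result of the test.

To run a scan **against** a table, we answer its settled tests from the table and make only the others. This does not change the scan's behavior on $x$. The **combine step** builds the table from a random sample of the scans. See Algorithm 1.

> **Algorithm 1** `BuildTable`$(s_1,\dots,s_t)$
> 1. Start with the initial table.
> 2. **for** $i=1,\dots,t$, run $A_{s_i}$ against the current table. After each test $(e,\theta)$ that is actually made, store $x_e$ if it is a hit, and set $\lambda(e)=\theta$ if it is a miss.
> 3. Return the table.

**Lemma 3.** *Fix $x$, and let $s_1,\dots,s_i,s$ be independent and uniform in $\{1,\dots,M\}$, where $i\ge0$. If $A_s$ is run against the table built from $s_1,\dots,s_i$, with or without further updates, then it makes at most $LN/(i+1)$ tests in expectation.*

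*Proof.* For each index $a$, let $\theta_a(e)$ be the largest threshold with which $A_a$ tests $e$ on input $x$, or $-\infty$ if it never tests $e$. This quantity does not depend on any table.

Once Algorithm 1 has processed $A_a$, every test $(e,\theta)$ with $\theta\le\theta_a(e)$ is settled, and it stays settled. Thus, $A_s$ makes a test on $e$ only if
$$\theta_s(e)>\theta_{s_j}(e)\qquad\text{for all }j\le i.$$
At most one of these $i+1$ independent, identically distributed values can be strictly larger than all the others. By symmetry, the event has probability at most $1/(i+1)$. There are $N$ entries, and each is tested at most $L$ times. ∎

In the **conquer step**, the table is frozen and each scan is run against it separately. Lemma 3 bounds only the average length of these reduced scans, and we do not know which of them are long. We therefore need a form of variable-time search [2]. The next lemma obtains one directly by assigning weights to decision trees, as in [4, 9].

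**Lemma 4.** *Consider a collection of scans that each accept or reject, and let $R,G\ge1$. Suppose we are promised that, on the given input, each scan has at most $G$ hits and the scans make at most $R$ tests in total. Then we can decide whether some scan accepts with $O(\sqrt{RG\log(2R)})$ quantum queries.*

*Proof.* We apply Theorem 2 on the set of inputs that satisfy the promise. The vector space has two coordinates for each internal node of each tree.

For a positive input $x$, we choose one scan that accepts $x$ and use the nodes on the path of $x$ in that tree. For a negative input $y$, we use the nodes on the paths of $y$ in all the trees. At a used node that tests entry $e$ and is the $j$-th node of its path, we set the two coordinates as follows.

| | hit | miss |
|---|---|---|
| $u_{x,e}$ | $(1/\sqrt G,\ 0)$ | $(0,\ 1/\sqrt j)$ |
| $v_{y,e}$ | $(\sqrt G,\ \sqrt j)$ | $(\sqrt G,\ 0)$ |

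All other coordinates are zero. At a node used by both inputs, the inner product is $0$ if both miss, and it is $1$ otherwise.

The scan chosen for $x$ rejects $y$, so their paths in its tree separate at some node. At each earlier node, either both inputs miss, or both hit with $x_e=y_e$. In either case, the node contributes nothing to the sum in Theorem 2. At the separating node, we have $x_e\ne y_e$ and at least one input hits, so this node contributes $1$.

Finally, $\sum_e\|u_{x,e}\|^2\le G\cdot(1/G)+H_R=1+H_R$. If scan $s$ makes $R_s$ tests on $y$, then
$$\sum_e\|v_{y,e}\|^2\le\sum_s(R_s\cdot G+G\cdot R_s)\le 2RG.$$
The lemma follows from Theorem 2. ∎

We now put the two steps together, using the random-improvement loop of Dürr and Høyer [11] to turn decisions into a minimum. See Algorithm 2.

> **Algorithm 2** `QuantumMinScan`$(A_1,\dots,A_M)$
> 1. Let $t=\lceil\sqrt M\rceil$, and draw $s_1,\dots,s_t$ independently and uniformly.
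> 2. Compute `BuildTable`$(s_1,\dots,s_t)$ by Theorem 1, aborting if it needs more than $40LNH_t$ tests or more than $tG$ hits.
> 3. Let $s=1$.
> 4. Compute the output, $z$, of $A_s$ by Theorem 1.
> 5. Apply Lemma 4, with $R=\lceil40MLN/t\rceil$, to the scans run against the table, to decide whether some output is less than $z$. If not, return $s$ and $z$.
> 6. Order the scans uniformly at random. By binary search with Lemma 4, set $s$ to the first scan in this order whose output is less than $z$. Go to line 4.

**Theorem 5.** *Suppose that each of $M$ scans on $\Sigma^N$ tests each entry at most $L$ times. There is a quantum algorithm with $M^{1/4}\sqrt{LNG}\cdot\mathrm{polylog}(LMN)$ queries that finds a scan with the smallest output, and that output, with probability at least $9/10$ on every input on which each scan has at most $G$ hits.*

*Proof.* For fixed $s_1,\dots,s_t$, Algorithm 1 is itself a scan, with at most $tG$ hits. By Lemma 3, its expected number of tests is at most $LNH_t$. By Markov's inequality, it aborts with probability at most $1/40$. Line 2 costs $O(\sqrt{tG\cdot LNH_t})$ queries.

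By Lemma 3 again, the $M$ scans run against the final table make at most $MLN/(t+1)$ tests in total, in expectation. Thus, with probability at least $39/40$, the promise of Lemma 4 holds for the whole collection, and hence for every subcollection. Since $R=O(\sqrt M\,LN)$, each use of Lemma 4 costs $\tilde O(M^{1/4}\sqrt{LNG})$ queries. Line 4 costs $O(\sqrt{LNG})$ queries.

Line 6 picks a uniformly random scan among those with output less than $z$. By induction on the number of such scans, the expected number of rounds is at most $H_M+1$. We stop after $100(H_M+1)$ rounds, which causes a failure with probability at most $1/100$.

There are then $O(\log^2(2M))$ calls to quantum subroutines, each computing a fixed function of the input. We repeat each call and take the majority answer, so that all calls are correct with probability at least $99/100$. The total failure probability is at most $2/40+2/100<1/10$. ∎

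Applied to breadth-first search, with $M=G=n$, $L=1$, and $N<n^2$, Theorem 5 already gives $\tilde O(n^{7/4})$ for the diameter, radius, and median of an unweighted graph.

## 4 Quantum Diameter, Radius, Median, and Minimum-Weight Cycles

In this section, we allow arbitrary positive integer weights. Dijkstra's algorithm is a scan, but each decrease-key operation is a hit, and there can be $\Theta(n^2)$ of these. We reduce the number of hits by using the power-of-two blocks of Dürr, Heiligman, Høyer, and Mhalla [10], and by examining the arcs that leave each block in a random order.

Fix a source $s$, and write $d(u)=d(s,u)$. Once $d(u)$ is known, the **key** of an arc $(u,v)$ of finite weight is the triple $(d(u)+w(u,v),u,v)$. Keys are compared lexicographically. The **$b$-shortlist** of a set of pairs is obtained in three steps: discard the pairs of infinite weight, keep the arc of smallest key for each head $v$, and then keep the $b$ smallest of these arcs (or all of them, if fewer remain).

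A shortlist can be maintained with one test per pair. A new pair $(u,v)$ enters the shortlist of the pairs seen so far in exactly the following cases:

- The list has an arc with head $v$, and $(u,v)$ has a smaller key. It replaces that arc.
- The list has no such arc and is full, and $(u,v)$ has a smaller key than its largest member. It replaces that member.
- The list has no such arc and is not full, and $w(u,v)<\infty$. It is added.

The list determines which case applies. Since the weights are integers, each condition has the form $w(u,v)<\theta$ for a known $\theta$. So a hit occurs exactly when the new pair enters the list.

Let $b(k)$ be the largest power of two that divides $k$, and let $\pi$ be an ordering of all pairs. Our scan is given in Algorithm 3.

> **Algorithm 3** `ShortestPathScan`$(s,\pi)$
> 1. Let $v_1=s$ and $d(s)=0$. Perform lines 2–4 for $k=1,\dots,n-1$.
> 2. Let $P_k=\{v_{k-b(k)+1},\dots,v_k\}$. Examining pairs in the order $\pi$, compute the $b(k)$-shortlist, $\Gamma_k$, of the pairs $(u,v)$ with $u\in P_k$ and $v\notin\{v_1,\dots,v_k\}$.
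> 3. Let $(u,v)$ be the arc of smallest key in $\Gamma_1\cup\dots\cup\Gamma_k$ with $v\notin\{v_1,\dots,v_k\}$. If there is none, give the remaining vertices distance $\infty$ and go to line 5.
> 4. Let $v_{k+1}=v$ and $d(v)=d(u)+w(u,v)$, and make $u$ the parent of $v$.
> 5. Examining pairs in the order $\pi$, compute the $1$-shortlist of the pairs $(u,s)$ with $u\neq s$ and $d(u)<\infty$.
> 6. Return the distances, the parents, and the arc found in line 5, if any.

**Lemma 6.** *Algorithm 3 finds a shortest-path tree from $s$, and a lightest directed cycle through $s$ if there is one. The sequence $v_1,v_2,\dots$ does not depend on $\pi$, and each pair is tested at most $L=\lfloor\log_2n\rfloor+1$ times.*

*Proof.* We claim that line 3 picks the arc $(u,v)$ of smallest key among all arcs leaving $\{v_1,\dots,v_k\}$.

Start from $k$ and repeatedly clear the lowest nonzero bit. The positive indices $k'$ obtained, including $k$ itself, give blocks $P_{k'}$ that partition $\{v_1,\dots,v_k\}$, and each satisfies $k-k'<b(k')$. Take the block containing $u$.

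Among the pairs examined for $\Gamma_{k'}$, the arc $(u,v)$ is the best one with head $v$. Any arc with a smaller key has its head in $\{v_{k'+1},\dots,v_k\}$, and there are fewer than $b(k')$ such heads. Hence, $(u,v)\in\Gamma_{k'}$, which proves the claim.

Thus, the scan follows Dijkstra's algorithm with a fixed tie-breaking rule. Line 5 minimizes $d(u)+w(u,s)$, so its arc, together with the tree path to $u$, is a lightest cycle through $s$. Each vertex lies in at most one block of each size, and the pairs tested in line 5 are tested nowhere else. ∎

**Lemma 7.** *Fix the graph, and let $\pi$ be uniformly random. With probability at least $1-3/n^2$, Algorithm 3 has at most $6nL^2$ hits for every source $s$.*

*Proof.* Consider the computation of one $b$-shortlist. By Lemma 6, it examines a fixed set of at most $n^2$ pairs, with fixed keys, in a uniformly random order. The $i$-th pair is a hit exactly when it belongs to the shortlist of the first $i$ pairs.

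We reveal the order backwards. Given the pairs after position $i$, all later hits are determined, and the $i$-th pair is uniform among the remaining $i$ pairs. So it is a hit with probability at most $b/i$. The number of hits, $h$, therefore satisfies
$$\mathbb E[2^h]\le\prod_{i\le n^2}(1+b/i)\le(3n^2)^b.$$
By Markov's inequality, $h>6b\log_2n$ with probability at most $(3/n^4)^b\le3/n^4$.

There are at most $n^2$ shortlists over all sources, so a union bound gives the stated probability. For one source, the values of $b$ sum to at most $(n-1)L+1\le nL$. ∎

**Theorem 8.** *The diameter, the radius, and a median of a directed or undirected $n$-vertex graph with positive integer weights can be found with $\tilde O(n^{7/4})$ quantum queries. So can a minimum-weight cycle of a directed graph.*

*Proof.* Draw $\pi$ at random. Let $A_s$ run `ShortestPathScan`$(s,\pi)$ and output the score of $s$, with the order on scores reversed in the case of the diameter. By Lemmas 6 and 7, with probability at least $1-3/n^2$, Theorem 5 applies with
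$$M=n,\qquad N<n^2,\qquad L=O(\log n),\qquad G=O(n\log^2n).$$
It finds the best source and its score with $\tilde O(n^{1/4}\sqrt{n^3})=\tilde O(n^{7/4})$ queries. If the path or cycle itself is wanted, one more use of Theorem 1 recovers it with $\tilde O(n^{3/2})$ queries. ∎

**Corollary 9.** *The same bound holds for finding a second shortest simple path between two given vertices and, for each fixed $k\ge3$, for finding a lightest cycle with exactly $k$ edges.*

*Proof.* For the first problem, we find one shortest path by Theorem 1 and Algorithm 3. Every other simple path between the two vertices omits one of its fewer than $n$ edges. We apply Theorem 5 to the scans that compute the distance with one of these edges deleted. By a union bound, the conclusion of Lemma 7 holds for all of them with probability at least $1-3/n$.

For the second problem, we color the vertices uniformly from $\mathbb Z_k$, keep only the arcs from a color $i$ to color $i+1$, and add $kW$ to each remaining weight. The length of every remaining directed cycle is a multiple of $k$, and every $k$-cycle is lighter than every longer cycle. A fixed optimal cycle survives with probability at least $k^{-k}$, so a constant number of uses of Theorem 8 suffices. ∎

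In Appendix A, we show that the bound for the median is tight up to polylogarithmic factors.

## 5 Discussion

It matters that the last step of our routine selects one score. The sum of all distances in a graph with a universal vertex determines the number of edges, so computing it takes $\Omega(n^2)$ queries by the lower bound for parity [3].

For the diameter, the radius, and the minimum-weight directed cycle, the exponent now lies between $3/2$ and $7/4$, and it would be interesting to determine it. Our lower bound uses the sum in the definition of the median, and it does not carry over to these problems. It does show that an improvement must use more about them than the hypotheses of Theorem 5.

## References

1. A. Abboud, F. Grandoni, and V. Vassilevska Williams. Subcubic equivalences between graph centrality problems, APSP and diameter. *SODA*, 2015.
2. A. Ambainis. Quantum search with variable times. *Theory of Computing Systems*, 47, 2010.
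3. R. Beals, H. Buhrman, R. Cleve, M. Mosca, and R. de Wolf. Quantum lower bounds by polynomials. *J. ACM*, 48, 2001.
4. S. Beigi and L. Taghavi. Quantum speedup based on classical decision trees. *Quantum*, 4:241, 2020.
5. M. Bun, R. Kothari, and J. Thaler. Quantum algorithms and approximating polynomials for composed functions with shared inputs. arXiv:1809.02254.
6. M. Bun and J. Thaler. Dual lower bounds for approximate degree and Markov–Bernstein inequalities. *Information and Computation*, 243, 2015.
7. K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. *Discrete & Computational Geometry*, 4, 1989.
8. A. Cornelissen, A. S. Gilani, and X. Zhou. A quantum lower bound for triangle finding. arXiv:2611.06751.
9. A. Cornelissen, N. S. Mande, and S. Patro. Improved quantum query upper bounds based on classical decision trees. *Quantum*, 9:1777, 2025.
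10. C. Dürr, M. Heiligman, P. Høyer, and M. Mhalla. Quantum query complexity of some graph problems. *SIAM J. Computing*, 35, 2006.
11. C. Dürr and P. Høyer. A quantum algorithm for finding the minimum. arXiv:quant-ph/9607014.
12. S. Fukuzawa, M. T. Goodrich, and S. Irani. Quantum combine and conquer and its applications to sublinear quantum convex hull and maxima set construction. *SoCG*, 2025.
13. A. S. Gilani, F. Le Gall, and X. Zhou. Improved quantum query bounds for Boolean matrix product verification. arXiv:2609.40180.
14. N. Goyal. Quantum query complexity of minimum weight cycles. arXiv:2612.25279.
15. N. Goyal. Quantum query complexity of weighted triangle problems. arXiv:2612.25266.
16. Y. Hamoudi and F. Magniez. Quantum time-space tradeoff for finding multiple collision pairs. *ACM Trans. Computation Theory*, 15, 2023.
17. F. Le Gall. Improved quantum algorithm for triangle finding via combinatorial arguments. *FOCS*, 2014.
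18. T. Lee, R. Mittal, B. W. Reichardt, R. Špalek, and M. Szegedy. Quantum query complexity of state conversion. *FOCS*, 2011.
19. C. Y.-Y. Lin and H.-H. Lin. Upper bounds on quantum query complexity inspired by the Elitzur–Vaidman bomb tester. *Theory of Computing*, 12, 2016.
20. F. Magniez, M. Santha, and M. Szegedy. Quantum algorithms for the triangle problem. *SIAM J. Computing*, 37, 2007.
21. N. Nisan and M. Szegedy. On the degree of Boolean functions as real polynomials. *Computational Complexity*, 4, 1994.
22. A. A. Sherstov. Approximating the AND-OR tree. *Theory of Computing*, 9, 2013.
23. R. Špalek. A dual polynomial for OR. arXiv:0803.4516.
24. V. Vassilevska Williams and R. Williams. Subcubic equivalences between path, matrix, and triangle problems. *J. ACM*, 65, 2018.
25. A. Wesołowski and J. Bao. Quantum algorithms and lower bounds for eccentricity, radius, and diameter in undirected graphs. arXiv:2502.20148.
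26. M. Zhandry. How to record quantum queries, and applications to quantum indifferentiability. *CRYPTO*, 2019.

## A A Lower Bound for Quantum Graph Medians

In this appendix, we prove that finding a median requires $\Omega(n^{7/4}/\log^8n)$ queries. We first reduce from the problem of checking claimed upper bounds on many overlapping counts. We then show that a fast algorithm for that problem would give a low-degree polynomial that behaves like OR, which is impossible.

Let $q$ be a sufficiently large prime, and put
$$m=q^2,\qquad r=\lceil4\log_2m\rceil,\qquad c=mr^2.$$
Let $\mathcal P=\mathbb F_q^2$ be the set of $m$ **points**, and let $\mathcal L$ be the set of $m$ non-vertical **lines**. Each line has $q$ points, and two lines share at most one. Let $\mathcal C$ be a set of $c$ **columns**.

An instance of **count checking** consists of matrices $X\in\{0,1\}^{\mathcal P\times\mathcal C}$ and $B\in\{0,1\}^{\mathcal L\times\mathcal C}$ and a vector $z\in\mathcal Z=\{-m,\dots,c+m\}^{\mathcal L}$. For a line $s$ and a column $v$, define
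$$o_{sv}=\bigvee_{a\in s}X_{av},\qquad f_s=\sum_{v\in\mathcal C}B_{sv}\,o_{sv}.$$
The instance is positive if $f_s\ge z_s$ for some line $s$.

**Lemma 10.** *Let $n_0=4m+4c+2$ and $n\ge5n_0$. Each instance defines an unweighted undirected $n$-vertex graph of diameter at most four, in which every adjacency bit is either an entry of $X$ or determined by $(B,z)$. The smallest distance sum in this graph is $K+\min_s(z_s-f_s)$, where $K$ depends only on $n$ and $q$.*

*Proof.* The vertices are $\mathcal L$, $\mathcal P$, $\mathcal C$, a set $Y$ of size $3c+2m$, two vertices $h_1$ and $h_2$, and a set $Y'$ of size $n-n_0\ge4n_0$. The edges are as follows.

- A point $a$ is adjacent to a column $v$ if $X_{av}=1$.
- A line $s$ is adjacent to its own points, to each column $v$ with $B_{sv}=0$, and to all of $Y'$.
- A line $s$ is adjacent to the first $g_s=c+m+2b_s-z_s$ vertices of $Y$, where $b_s=\sum_vB_{sv}$. Note that $0\le g_s\le|Y|$.
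- The vertex $h_1$ is adjacent to $h_2$ and to all of $\mathcal L\cup\mathcal P\cup Y$, and $h_2$ is adjacent to all of $\mathcal C$.

Every vertex is within distance two of $h_1$, so the diameter is at most four.

The only common neighbors of a line and a column are points. Thus, $d(s,v)=1$ if $B_{sv}=0$, and otherwise $d(s,v)=3-o_{sv}$. So the distances from $s$ to $\mathcal C$ sum to $c+2b_s-f_s$. Those from $s$ to $Y$ sum to $2|Y|-g_s$, and those to the remaining vertices sum to a number that depends only on $n$ and $q$. Hence, the distance sum of $s$ is $K+z_s-f_s$.

This sum is at most $|Y'|+3n_0$. A vertex that is not a line has no neighbor in $Y'$, so its distance sum is at least $2(|Y'|-1)$, which is larger. ∎

From now on, the entries of $X$ are independent and equal to $1$ with probability $p=1/q$, and $B$ is independent and uniform. We expand functions of $X$ in the orthonormal basis
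$$\chi_S(X)=\prod_{e\in S}\frac{X_e-p}{\sigma},\qquad\text{where }\sigma=\sqrt{p(1-p)}.$$
We write $g^{\le\ell}$ and $g^{>\ell}$ for the parts of a function $g$ with $|S|\le\ell$ and $|S|>\ell$, and we write $\|g\|^2=\mathbb E|g(X)|^2$.

The next lemma says that a query raises the degree by only about $\sqrt p$. It is a form of the standard recording bound for biased bits [8, 16, 26].

**Lemma 11.** *Fix $B$ and $z$, and let $A(X)$ be the acceptance probability of a $T$-query algorithm on the graph of Lemma 10. Then $\|A^{>\ell}\|\le2^{-\ell}\exp(8T\sqrt p)$ for every $\ell\ge0$.*

*Proof.* For a vector-valued function $\psi=\sum_S\psi_S\chi_S$, let $\|\psi\|_*^2=\sum_S4^{|S|}\|\psi_S\|^2$. Applying a contraction that does not depend on $X$ cannot increase this norm.

In the phase basis, a query multiplies each coordinate of $\psi$ by a constant sign or by some $(-1)^{X_e}$. For $e\notin S$, multiplication by $(-1)^{X_e}$ acts on the weighted coefficients of $\chi_S$ and $\chi_{S\cup\{e\}}$ by the matrix
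$$\begin{pmatrix}1-2p&-\sigma\\-4\sigma&2p-1\end{pmatrix}.$$
Splitting it into its diagonal and off-diagonal parts shows that its norm is at most $1+4\sqrt p$.

Now, $A(X)=\langle0|U_X^\dagger\Pi U_X|0\rangle$, where $U_X$ is the algorithm and $\Pi$ is its accepting projector. This expression is built from $2T$ queries and contractions that do not depend on $X$. Hence,
$$2^\ell\|A^{>\ell}\|\le\|A\|_*\le(1+4\sqrt p)^{2T}\le\exp(8T\sqrt p).\qquad∎$$

We next show that a character of the counts has high degree whenever many of its frequencies are large. Define
$$\Lambda=3r^2,\qquad k=\lfloor q/r\rfloor,\qquad\beta=\frac1{40\Lambda^2},\qquad\eta=\frac{32}{\beta k},\qquad\ell=\frac{c}{200\eta}.$$
Then $\eta\to0$ as $q\to\infty$, and $\ell=\Theta(m^{3/2}/r^3)$. Call an angle in $[-\pi,\pi]$ **large** if its absolute value exceeds $1/(2\Lambda)$, and **small** otherwise.

**Lemma 12.** *Suppose that $\alpha\in[-\pi,\pi]^{\mathcal L}$ has at least $k$ large coordinates. For each $B$, regard $\varphi=e^{\mathrm i\langle\alpha,f\rangle}$ as a function of $X$. Then $\mathbb E_B\|\varphi^{\le\ell}\|\le e^{-c/25}$.*

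*Proof.* Obtain $X'$ from $X$ by resampling each entry independently with probability $\eta$, and define $o'_{sv}$ from $X'$. Then
$$(1-\eta)^\ell\|\varphi^{\le\ell}\|^2\le\sum_S(1-\eta)^{|S|}|\varphi_S|^2=\mathbb E\big[\varphi(X)\overline{\varphi(X')}\big].\tag{1}$$
For fixed $X$ and $X'$, averaging over $B$ gives
$$\mathbb E_B\big[\varphi(X)\overline{\varphi(X')}\big]=\prod_{v\in\mathcal C}\prod_{s\in\mathcal L}\frac{1+e^{\mathrm i\alpha_s(o_{sv}-o'_{sv})}}2.$$
Every factor has absolute value at most $1$. If $\alpha_s$ is large and $o_{sv}\ne o'_{sv}$, its absolute value is $|\cos(\alpha_s/2)|\le1-\beta$.

Fix a set $\mathcal K$ of $k$ lines with large coordinates, and let $D_v$ count the lines $s\in\mathcal K$ with $o_{sv}\ne o'_{sv}$. The columns are independent, so the average of (1) over $B$ is at most $\prod_v\mathbb E[(1-\beta)^{D_v}]$.

Fix a column $v$, and let $U=\{s\in\mathcal K:o_{sv}=0\}$. Since $(1-1/q)^q\ge1/4$, we have $\mathbb E|U|\ge k/4$. As $|U|\le k$, it follows that $|U|\ge k/8$ with probability at least $1/7$.

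Each line of $\mathcal K$ has at least $q-k\ge q/2$ points that lie on no other line of $\mathcal K$. Condition on $X$. For $s\in U$, the entry in column $v$ of at least one such point becomes $1$ in $X'$ with probability at least
$$1-(1-\eta/q)^{q/2}\ge\eta/4.$$
These events are independent for different lines, and each adds one to $D_v$. Thus, if $|U|\ge k/8$, then
$$\mathbb E\big[(1-\beta)^{D_v}\mid X\big]\le(1-\beta\eta/4)^{k/8}\le e^{-1}.$$
Hence, $\mathbb E[(1-\beta)^{D_v}]\le6/7+e^{-1}/7\le e^{-0.09}$.

Finally, $(1-\eta)^{-\ell}\le e^{2\eta\ell}=e^{0.01c}$. So (1) gives $\mathbb E_B\|\varphi^{\le\ell}\|^2\le e^{-0.08c}$, and the lemma follows by the Cauchy–Schwarz inequality. ∎

We will set $z=f-y$ for a random vector $y$, so that the instance is positive exactly when some $y_s\ge0$. For this we need two distributions for $y_s$ that small frequencies cannot tell apart. The use of squares below follows Špalek's dual polynomial for OR [23], and substituting two such distributions for each input bit is a standard way to prove composition lower bounds [6, 22]. For a finitely supported function $\mu$ on $\mathbb Z$, write $\hat\mu(\alpha)=\sum_y\mu(y)e^{-\mathrm i\alpha y}$. Let $J=\lfloor m/\Lambda\rfloor$.

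**Lemma 13.** *There are probability distributions $\mu_0$ and $\mu_1$ on $\{-m,\dots,m\}$ such that*

1. *$\mu_0(\{y:y\ge0\})\le m^{-3}$;*
2. *$\mu_1(0)\ge1/(2r)$;*
3. *$|\hat\mu_1(\alpha)-\hat\mu_0(\alpha)|\le4^{-J}$ for every small angle $\alpha$.*

*Proof.* Let $D=\{\Lambda j:|j|\le J\}\cup\{-i^2:1\le i\le r\}$. This subset of $\{-m,\dots,m\}$ has $d+1$ elements, where $d=2J+r$. For $y\in D$, put
$$\delta(y)=\frac{\prod_{y'\in D\setminus\{0\}}(-y')}{\prod_{y'\in D\setminus\{y\}}(y-y')},$$
so that $\delta(0)=1$.

For a smooth function $g$, the sum $\sum_y\delta(y)g(y)$ is the numerator above times the divided difference of $g$ on $D$. By the Hermite–Genocchi formula, that divided difference has absolute value at most $\sup|g^{(d)}|/d!$. The numerator has absolute value at most $\Lambda^d(J!)^2\le\Lambda^dd!$. Therefore,
$$|\hat\delta(\alpha)|\le(\Lambda|\alpha|)^d.$$
In particular, $\sum_y\delta(y)=0$, and $|\hat\delta(\alpha)|\le4^{-J}$ for small $\alpha$.

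For $y\ne0$, we have $|\delta(y)|=\prod_{y'\in D\setminus\{0,y\}}|y'|/|y-y'|$. Thus, for $j\ne0$,
$$|\delta(\Lambda j)|=\frac{(J!)^2}{(J+j)!\,(J-j)!}\prod_{i=1}^r\frac{i^2}{|\Lambda j+i^2|}\le2^{-r},$$
and these values sum to at most $2J\cdot2^{-r}\le m^{-3}$. For $1\le i\le r$,
$$|\delta(-i^2)|=\frac{2(r!)^2}{(r+i)!\,(r-i)!}\prod_{j=1}^J\Big(1-\frac{i^4}{\Lambda^2j^2}\Big)^{-1}\le2\Big(1-\frac{\pi^2}{54}\Big)^{-1}\le\frac52.$$
So the positive and negative parts of $\delta$ have the same mass, $\omega$, and $1\le\omega\le2r$. We take $\mu_1=\max(\delta,0)/\omega$ and $\mu_0=\max(-\delta,0)/\omega$, and all three properties follow. ∎

We finish with the polynomial method, using the following result of Ehlich and Zeller and of Rivlin and Cheney, as stated by Nisan and Szegedy [21].

**Theorem 14** ([21]). *Let $g$ be a real polynomial with $b_1\le g(j)\le b_2$ for every integer $j\in[0,m]$, and suppose that $|g'(\xi)|\ge\gamma$ for some real $\xi\in[0,m]$. Then $\deg g\ge\sqrt{\gamma m/(\gamma+b_2-b_1)}$.*

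**Theorem 15.** *Finding a median of an unweighted undirected $n$-vertex graph of diameter at most four, or finding its distance sum, requires $\Omega(n^{7/4}/\log^8n)$ quantum queries.*

*Proof.* Let $q$ be the largest prime with $5n_0\le n$. By Bertrand's postulate, $m=\Theta(n/\log^2n)$. Suppose that an algorithm solves count checking with error at most $1/m$, using
$$T\le\ell\sqrt q/50$$
queries to the graph of Lemma 10. Let $A(X,B,z)$ be its acceptance probability. We derive a contradiction.

By Lemma 11, $\|A^{>\ell}\|\le e^{-\ell/2}\le e^{-c/25}$ for every $B$ and $z$. For $\varphi=e^{\mathrm i\langle\alpha,f\rangle}$, both $A$ and $\varphi$ are bounded by $1$, so $|\mathbb E_X[A\varphi]|\le\|\varphi^{\le\ell}\|+\|A^{>\ell}\|$. Define
$$\nu(\alpha)=\sum_{z\in\mathcal Z}e^{-\mathrm i\langle\alpha,z\rangle}\,\mathbb E_{X,B}\big[A(X,B,z)\,e^{\mathrm i\langle\alpha,f\rangle}\big].$$
We always have $|\nu(\alpha)|\le|\mathcal Z|$. By Lemma 12, we also have
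$$|\nu(\alpha)|\le2|\mathcal Z|e^{-c/25}\qquad\text{if }\alpha\text{ has at least }k\text{ large coordinates.}\tag{2}$$

For $y\in\{-m,\dots,m\}^{\mathcal L}$, the vector $f-y$ always lies in $\mathcal Z$. Let $\alpha$ be uniform in $[-\pi,\pi]^{\mathcal L}$. Then $\mathbb E_\alpha[e^{\mathrm i\langle\alpha,f-y-z\rangle}]$ is the indicator of $z=f-y$, so
$$\mathbb E_{X,B}[A(X,B,f-y)]=\mathbb E_\alpha\big[\nu(\alpha)e^{-\mathrm i\langle\alpha,y\rangle}\big].$$

For $u\in\{0,1\}^{\mathcal L}$, draw each $y_s$ independently from $\mu_{u_s}$, and let $F(u)\in[0,1]$ be the resulting acceptance probability. Then
$$F(u)=\mathbb E_\alpha\Big[\nu(\alpha)\prod_{s\in\mathcal L}\Big(\hat\mu_0(\alpha_s)+u_s\big(\hat\mu_1(\alpha_s)-\hat\mu_0(\alpha_s)\big)\Big)\Big].$$
This is a multilinear polynomial in $u$, and its coefficients are real because its values are.

Consider the coefficient of a monomial of degree at least $2k$. If $\alpha$ has at least $k$ large coordinates, we bound its contribution by (2). Otherwise, at least $k$ variables of the monomial have small coordinates, and we apply Lemma 13(3) to each of them. Every other factor in the product has absolute value at most $2$. Thus, all coefficients of degree at least $2k$ together have absolute sum at most
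$$4^m|\mathcal Z|\big(2e^{-c/25}+4^{-Jk}\big).$$
Since $|\mathcal Z|=e^{O(mr)}$, $c=mr^2$, and $Jk=\Theta(mq/r^3)$, this is at most $1/m$ for large $q$. So $F$ is within $1/m$, at every Boolean point, of a polynomial $\tilde F$ of degree less than $2k$.

If $u=0$, then by Lemma 13(1) the instance is negative with probability at least $1-m^{-2}$, so $F(0)\le2/m$. If $u$ has exactly one nonzero coordinate, then by Lemma 13(2) the instance is positive with probability at least $1/(2r)$, so $F(u)\ge(1-1/m)/(2r)$.

Let $g(j)$ be the average of $\tilde F$ over the inputs of Hamming weight $j$. By symmetrization [21], $g$ is a polynomial of degree less than $2k$. It takes values in $[-1/m,1+1/m]$ at $0,\dots,m$, and $g(1)-g(0)\ge1/(4r)$. By the mean value theorem and Theorem 14,
$$\frac{2q}r\ge2k>\sqrt{\frac m{8r}}=\frac q{\sqrt{8r}},$$
which is false once $r\ge32$.

Hence, error $1/m$ requires more than $\ell\sqrt q/50=\Omega(m^{7/4}/r^3)$ queries. Taking the majority of $O(r)$ runs reduces the error from $1/3$ to $1/m$, so bounded-error count checking requires
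$$\Omega(m^{7/4}/r^4)=\Omega(n^{7/4}/\log^{15/2}n)$$
queries. By Lemma 10, so does computing the smallest distance sum. Finally, the distance sum of a given median can be computed with $O(n^{3/2})$ queries, by applying Theorem 1 to breadth-first search. So the bound also holds for finding a median. ∎
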